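\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\cd}{cd}

\title[Flat tori and analytic metrics]{The flat torus theorem fails for real-analytic manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq 4$ we construct a closed real-analytic Riemannian manifold without conjugate points whose fundamental group contains $\Z^{n-2}$, but which contains no totally geodesic flat $2$-torus. The examples also show that the flat strip theorem and the flat closing theorem of Bangert--Schroeder fail for analytic metrics without conjugate points, and they give a negative answer to a question of Dibble on Busemann functions.

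The proof uses a stability theorem for the absence of conjugate points and analytic interpolation along a compact hypersurface. We also prove that analyticity does constrain closed geodesics: the union of the axes of a deck transformation has dimension equal to the cohomological dimension of its centralizer, and the centralizer has nonzero homology in that degree. As a result, some closed nonpositively curved manifolds carry no analytic metric without conjugate points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed Riemannian manifold $M$ has \emph{no conjugate points} if any two points of its universal cover are joined by a unique geodesic. Nonpositive sectional curvature implies this property, and a long-standing problem is to decide which rigidity theorems of nonpositive curvature follow from it. A basic one is the \emph{flat torus theorem} of Gromoll--Wolf~\cite{GW} and Lawson--Yau~\cite{LY}: if $M$ has nonpositive curvature and $\pi_1(M)$ contains $\Z^k$, then $M$ contains an immersed totally geodesic flat $k$-torus. We show that this fails for manifolds without conjugate points even when the metric is real-analytic.

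\subsection*{Previous results}
O'Sullivan~\cite{OS} extended the flat torus theorem to manifolds without focal points. Without conjugate points, it holds when $M$ is itself a torus, by the theorems of Hopf~\cite{Hopf} and Burago--Ivanov~\cite{BI}. Croke and Schroeder~\cite{CS} studied its algebraic consequences for \emph{analytic} metrics without conjugate points, and proved that abelian subgroups are undistorted. Their results were later completed and extended to smooth metrics by Lebedeva~\cite{Leb}, Ivanov--Kapovitch~\cite{IK} and Dibble~\cite{Dib}.

The geometric statements are known to fail for smooth metrics. Burns~\cite{Burns} found a smooth counterexample to the flat strip theorem. An unpublished smooth counterexample to the flat torus theorem, which we know only by report, is due to Kleiner. A recent preprint of OpenAI~\cite{OAI} constructs a smooth closed $3$-manifold without conjugate points which admits no nonpositively curved metric at all.

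As far as we know, the analytic case has remained open. There are two obstacles to deducing it from the smooth case. Constructions such as that of~\cite{OAI} glue pieces with continuous symmetry, whereas local Killing fields of an analytic metric extend to the whole universal cover~\cite{Nom}. Nor can one simply approximate, because a metric without conjugate points whose geodesic flow is not Anosov is a $C^2$-limit of metrics with conjugate points~\cite{Rug}. In nonpositive curvature, analyticity even helps to produce flat tori: Bangert and Schroeder~\cite{BS} proved that a closed analytic manifold of nonpositive curvature which contains a $k$-flat contains a closed one.

\subsection*{Main results}
A \emph{$k$-flat}, a \emph{flat torus} or a \emph{flat strip} in $M$ is a totally geodesic isometric immersion of $\R^k$, of a Euclidean torus, or of $\R\times(0,a)$, respectively.

\begin{thmintro}\label{thmA}
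For every $n\geq4$ there is a closed analytic $n$-manifold $M$, with $\Z^{n-2}\subset\pi_1(M)$, and a smooth nonpositively curved metric on $M$ which is a $C^\infty$-limit of real-analytic metrics $g$ with the following properties.
\begin{enumerate}
\item The metric $g$ has no conjugate points.
\item $(M,g)$ contains no flat torus of dimension $\geq2$.
\item The largest dimension of a flat in $(M,g)$ is $n-3$.
\item If $n=4$, then $(M,g)$ contains no flat strip, although its universal cover contains distinct complete geodesics at bounded distance from each other.
\end{enumerate}
\end{thmintro}

For $n\geq5$, items (2) and (3) show that the theorem of Bangert--Schroeder does not extend to manifolds without conjugate points either.

For commuting deck transformations $\alpha$ and $\gamma$, let $B(\alpha,\gamma)$ be the normalized amount by which $\alpha$ shifts the Busemann function of an axis of $\gamma$ (see \S\ref{sec:axes_background}). On a subgroup carried by a flat torus, $B$ is an inner product. Dibble asks at the end of~\cite{Dib} whether, in general, the matrix $[B(\gamma_i,\gamma_j)]$ must be nonsingular for linearly independent commuting elements $\gamma_1,\dots,\gamma_k$. He notes that this is true for $k=2$. It is false for every $k\geq3$.

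\begin{thmintro}\label{thmB}
For the metrics of Theorem~\ref{thmA}, the asymptotic norm of the subgroup $\Z^{n-2}$ is not Euclidean. If $n\geq5$, they can be chosen so that, for each of them, there are linearly independent $\gamma_1,\dots,\gamma_{n-2}\in\Z^{n-2}$ with $\det[B(\gamma_i,\gamma_j)]=0$.
\end{thmintro}

Analyticity nevertheless restricts the closed geodesics in each single free homotopy class. Let $Z(\gamma)$ denote the centralizer of a deck transformation $\gamma$, and $A_\gamma$ the union of its axes.

\begin{thmintro}\label{thmC}
Let $M$ be a closed real-analytic Riemannian manifold without conjugate points, and let $\gamma\in\pi_1(M)$ be nontrivial.
\begin{enumerate}
\item The set $A_\gamma$ is contractible, its dimension $d$ is the cohomological dimension of $Z(\gamma)$, and $H_d(Z(\gamma);\Z/2)\neq0$.
\item If $Z(\gamma)$ is cyclic, the free homotopy class of $\gamma$ contains exactly one closed geodesic. Otherwise it contains uncountably many.
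\item If $Z(\gamma)\cong\Z^2$, then $A_\gamma/Z(\gamma)$ is homeomorphic to a $2$-torus.
\end{enumerate}
\end{thmintro}

For surfaces, (2) is essentially classical~\cite{Morse}. Item (1) gives a topological obstruction which has no smooth counterpart.

\begin{corintro}\label{corD}
In every dimension $n\geq3$ there is a closed manifold with a smooth metric of nonpositive curvature which is not homotopy equivalent to any closed real-analytic Riemannian manifold without conjugate points.
\end{corintro}

\subsection*{Stability of the absence of conjugate points}
Theorem~\ref{thmA} starts from a nonpositively curved metric $g_0$ whose planes of zero curvature are all tangent to finitely many flat tori of codimension two. Let $\Lambda$ be the set of directions tangent to these tori. The following result says that, to keep a small perturbation of $g_0$ free of conjugate points, it suffices to control a finite jet along one submanifold of phase space. The hypotheses are made precise in Section~\ref{sec:stability}.

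\begin{thmintro}[Theorem~\ref{thm:stability}]\label{thmE}
Let $g$ be close to $g_0$. Suppose that, after a contact change of coordinates close to the identity, the Hamiltonian of $g$ agrees to third order along $\Lambda$ with a translation invariant Hamiltonian whose flow preserves $\Lambda$. Then $g$ has no conjugate points.
\end{thmintro}

\subsection*{Strategy}
A neighborhood of a flat torus of $g_0$ is a product $T\times D$ of a torus and a disc. We perturb $g_0$ there, keeping its invariance under translations of $T$. The geodesics of $T\times\{0\}$ with a given momentum move to a torus $T\times\{z\}$, and we make $z$ depend on the momentum. This destroys the flat torus. Invariant metrics on $T^2\times[0,1]$ with a concave dual metric play a similar role in~\cite{OAI}.

The main point is to choose the perturbation so that all these points $z$ lie on one small \emph{circle} $C\subset D$. Then $T\times C$ is a compact analytic hypersurface near which the perturbed metric is analytic. Cartan's theorems give a nearby metric which is analytic on all of $M$ and has the same $3$-jet along $T\times C$. This metric need not have any local symmetry, but Theorem~\ref{thmE} applies to it.

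For Theorem~\ref{thmC} we use an argument by which Dular--Schlenker~\cite{DS} and Dular~\cite{Dul} prove injectivity of the bending map. One first determines the homotopy type of a compact analytic set by retracting a neighborhood onto it, and then reads off its dimension from its fundamental class modulo $2$.

\subsection*{Dimension three}
We do not decide whether the flat torus theorem holds for analytic $3$-manifolds without conjugate points. In that dimension the displaced tori would fill an open set, so the interpolation step is not available.

\subsection*{Organization}
Section~\ref{sec:background} recalls what we need about geodesic flows, axes and analytic sets. Theorem~\ref{thmE} is proved in Section~\ref{sec:stability}, and Theorems~\ref{thmA} and~\ref{thmB} in Section~\ref{sec:examples}. Section~\ref{sec:axes}, which is independent of these two sections, proves Theorem~\ref{thmC} and Corollary~\ref{corD}.

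\section{Background}\label{sec:background}

Throughout, $M$ is closed and connected, and ``analytic'' means real-analytic.

\subsection{Geodesic flows as contact flows}
To compare different metrics we work on the compact manifold
\[
S=(T^*M-0)/\R_{>0}.
\]
The kernel of the Liouville form defines a contact distribution $\Xi\subset TS$. It contains the vertical bundle $\cV$, tangent to the fibres of $S\to M$.

By a \emph{Hamiltonian} we mean a smooth function $H$ on $T^*M-0$ which is positively homogeneous of degree one. Its $C^r$-norm is measured on a fixed unit cosphere bundle. Its flow commutes with dilations and preserves the Liouville form. It therefore induces a flow $\phi^H_t$ on $S$ which preserves $\Xi$, with generator $\vec H$. A symplectomorphism $\Psi$ of $T^*M-0$ is \emph{homogeneous} if it commutes with dilations. It then acts on $S$, preserves $\Xi$, and satisfies
\begin{equation}\label{eq:conjugacy}
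\phi_t^{H\circ\Psi}=\Psi^{-1}\circ\phi^H_t\circ\Psi .
\end{equation}

A metric $g$ defines the Hamiltonian $H_g=|\cdot|_g$. It identifies $S$ with the unit tangent bundle, $\phi_t^{H_g}$ with the geodesic flow, and $\Xi_v$ with $v^\perp\oplus v^\perp$. The orbits of $d\phi_t^{H_g}$ in $\Xi$ are then the pairs $(J(t),J'(t))$, where $J$ is a normal Jacobi field, and $\cV=\{J=0\}$. Thus $g$ has no conjugate points if and only if $d\phi_t^{H_g}(\cV)\cap\cV=0$ for all $t>0$.

\subsection{Axes and Busemann functions}\label{sec:axes_background}
Suppose that $M$ has no conjugate points, and let $X$ be its universal cover. For a nontrivial deck transformation $\gamma$, put $d_\gamma(x)=d(x,\gamma x)$ and $\ell(\gamma)=\min d_\gamma>0$. An \emph{axis} of $\gamma$ is a unit speed geodesic which $\gamma$ translates forward along itself. The Busemann function of a geodesic $c$ is $b_c(x)=\lim_{t\to+\infty}(d(x,c(t))-t)$.

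\begin{proposition}[{Croke--Schroeder~\cite{CS}, Ivanov--Kapovitch~\cite[\S\S2--4]{IK}}]\label{prop:axes}
Let $c$ be an axis of $\gamma$.
\begin{enumerate}
\item The set $A_\gamma$ is both the minimum set and the critical set of $d_\gamma$. Every axis is translated by $\ell(\gamma)$.
\item The function induced by $d_\gamma$ on $X/Z(\gamma)$ is proper.
\item The function $b_c$ decreases at unit rate along every axis of $\gamma$.
\item For $\alpha\in Z(\gamma)$, the number $b_c(x)-b_c(\alpha x)$ depends neither on $x$ nor on $c$.
\end{enumerate}
\end{proposition}

In particular $\ell(\gamma)=\lim_{m\to\infty} d(x,\gamma^mx)/m$. The restriction of $\ell$ to a subgroup $\Z^k$ is called its \emph{asymptotic norm}. Following~\cite{Dib}, set
\[
B(\alpha,\gamma)=\ell(\gamma)\bigl(b_c(x)-b_c(\alpha x)\bigr).
\]
This is additive in $\alpha$. Taking $x$ on an axis of $\alpha$, and using that $b_c$ is $1$-Lipschitz, we get
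\begin{equation}\label{eq:CS}
B(\gamma,\gamma)=\ell(\gamma)^2,\qquad |B(\alpha,\gamma)|\leq\ell(\alpha)\ell(\gamma).
\end{equation}

\subsection{Real-analyticity}

\begin{theorem}[\L ojasiewicz~\cite{Loj}, Borel--Haefliger~\cite{BH}, Sullivan~\cite{Sul}]\label{thm:analytic_sets}
Let $A\neq\emptyset$ be the zero set of an analytic function on an analytic manifold $N$.
\begin{enumerate}
\item There is a locally finite triangulation of $N$ in which $A$ is a subcomplex.
\item If $A$ is compact of dimension $d$, then $H_d(A;\Z/2)\neq0$.
\item The link in $A$ of each point of $A$ has even Euler characteristic.
\end{enumerate}
\end{theorem}

We also use the following results of Cartan~\cite{Car} and Grauert~\cite{Gra}. A closed analytic manifold embeds analytically in a Euclidean space. An analytic vector bundle over it is generated by its global analytic sections, and its sheaf of analytic sections has vanishing $H^1$. By Weierstrass approximation, analytic sections are therefore $C^\infty$-dense among smooth ones.

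\begin{lemma}\label{lem:interpolation}
Let $\Sigma$ be a compact analytic hypersurface without boundary in the closed analytic manifold $M$. Let $g$ be a smooth metric which is analytic near $\Sigma$. Then $g$ is a $C^\infty$-limit of analytic metrics having the same $3$-jet as $g$ at every point of $\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the sheaf of analytic sections of $F=S^2T^*M$, and let $\mathcal I$ be the ideal sheaf of $\Sigma$. The sheaf $\mathcal I^4\mathcal F$ is locally free, so it is the sheaf of sections of an analytic bundle $F'$. Its inclusion in $\mathcal F$ comes from a bundle map $j\colon F'\to F$, which is locally multiplication by the fourth power of an equation of $\Sigma$.

The metric $g$ defines a global section of $\mathcal F/\mathcal I^4\mathcal F$. Since $H^1(M,\mathcal I^4\mathcal F)=0$, it lifts to an analytic section $h$ of $F$. As $j$ is an isomorphism off $\Sigma$, we have $g-h=j(h')$ for a smooth section $h'$ of $F'$. Let $h'_i$ be analytic sections converging to $h'$. The tensors $h+j(h'_i)$ are analytic, converge to $g$, and have the required jets. They are positive definite for large $i$.
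\end{proof}

\section{Stability of the absence of conjugate points}\label{sec:stability}

Write $n=k+2$ with $k\geq2$. Let $D=\{z\in\R^2:|z|\leq1/2\}$, and let $g_{\HH}$ be the hyperbolic metric of the Klein model, so that $|z|=\tanh r$ at distance $r$ from the origin.

\begin{definition}\label{def:tubes}
A metric $g_0$ on $M$ has \emph{standard tubes} if the following conditions hold.
\begin{enumerate}
\item $M$ contains an embedded copy of $T\times D$, where $T$ is a nonempty finite disjoint union of tori $\R^k/L_i$, and on it
\begin{equation}\label{eq:tube}
g_0=g_{\HH}+\frac{|dx|^2}{1-|z|^2},\qquad (x,z)\in T\times D .
\end{equation}
\item Every $2$-plane which is not tangent to $T\times\{0\}$ has negative curvature.
\end{enumerate}
\end{definition}

Fix such a metric, and write $H_0=H_{g_0}$. Let $p\in\R^k$ and $\eta\in\R^2$ be the momenta dual to $x$ and $z$. The norm $|p|$ and the products $\langle p,a\rangle$, for $a\in\R^k$, are Euclidean. Over the tubes,
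\[
H_0^2=|\eta|_{\HH}^2+(1-|z|^2)|p|^2 .
\]
Put $\Lambda=\{z=0,\ \eta=0\}\subset S$, and let $\rho$ be the distance to $\Lambda$ in the Sasaki metric of $g_0$. Fix a small closed tubular neighborhood $W$ of $\Lambda$ on which $p\neq0$. For $a\in\R^k$, the translations $x\mapsto x+ta$ generate a Killing field $K_a$ on $T\times D$ and a vector field $\partial_a$ on the part of $S$ above it. The Liouville form takes the value $\langle p,a\rangle$ on $\partial_a$. Hence
\[
E=\{\partial_a:\langle p,a\rangle=0\}
\]
is a smooth subbundle of $\Xi|_W$ of rank $k-1$.

\begin{definition}\label{def:adapted}
A Hamiltonian is \emph{adapted} if, near $\Lambda$, it is a sum $H'+H''$ of two Hamiltonians such that
\begin{enumerate}
\item $H'$ does not depend on $x$, and $\vec H'$ is tangent to $\Lambda$;
\item $H''$ vanishes along $\Lambda$ together with its derivatives of order $\leq3$.
\end{enumerate}
\end{definition}

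Adapted Hamiltonians form a vector space which contains $H_0$.

\begin{theorem}\label{thm:stability}
Let $g_0$ have standard tubes. Let $g$ be a smooth metric and $\Psi$ a homogeneous symplectomorphism such that $H_g\circ\Psi$ is adapted. If $(g,\Psi)$ lies in a sufficiently small $C^\infty$-neighborhood of $(g_0,\mathrm{id})$, depending only on $g_0$, then:
\begin{enumerate}
\item $g$ has no conjugate points;
\item every nonzero orbit of $d\phi_t^{H_g}$ in $\Xi$ which is bounded for $t\in\R$ lies in $d\Psi(E|_\Lambda)$.
\end{enumerate}
\end{theorem}

We use a quadratic form which increases along the linearized flow, a method that goes back to Lewowicz~\cite{Lew} and Wojtkowski~\cite{Woj}. Here the increase is not strict, and the work consists in controlling it near $\Lambda$.

In the two lemmas below, all identifications, norms and covariant derivatives are those of $g_0$. For $\zeta=(J,J')\in\Xi$, put
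\[
Q(\zeta)=\langle J,J'\rangle,\qquad \cD_H(\zeta)=\frac{d}{dt}\Big|_{t=0}Q\bigl(d\phi^H_t\zeta\bigr).
\]
We use the same letters for the associated symmetric bilinear forms. The form $\cD_H$ depends linearly on the $2$-jet of $H$. Over $W$, write $\zeta=\zeta^E+\zeta^\perp$ for the orthogonal decomposition relative to $E$.

\begin{lemma}\label{lem:coercive}
The form $\cD_{H_0}$ is positive definite over $S-\Lambda$. There is $c>0$ such that, over $W$,
\[
\cD_{H_0}(\zeta)\geq c\bigl(|\zeta^\perp|^2+\rho^2|\zeta|^2\bigr).
\]
Moreover, $Q(\zeta)=0$ for all $\zeta\in E|_\Lambda$.
\end{lemma}

\begin{proof}
At a unit vector $v$, the Jacobi equation gives
\[
\cD_{H_0}(\zeta)=|J'|^2-\langle R(J,v)v,J\rangle .
\]
If $v\notin\Lambda$, every plane containing $v$ has negative curvature. This proves the first assertion.

Denote the components of a vector tangent to $T\times D$ by the superscripts $T$ and $D$. The metric~\eqref{eq:tube} is $g_{\HH}+\cosh^2(r)|dx|^2$. Its curvature operator is $-\tanh^2r=-|z|^2$ on bivectors tangent to $T$, and $-1$ on their orthogonal complement. Therefore
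\[
-\langle R(J,v)v,J\rangle=|J|^2-(1-|z|^2)|v^T\wedge J^T|^2\geq|J^D|^2+\varrho^2|J^T|^2,
\]
where $\varrho^2=|z|^2+(1-|z|^2)|v^D|^2\leq1$ is comparable to $\rho^2$ on $W$. It follows that
\begin{equation}\label{eq:coercive}
\cD_{H_0}(\zeta)\geq\tfrac12\bigl(|J^D|^2+|J'|^2+\varrho^2|\zeta|^2\bigr).
\end{equation}

The vector $\partial_a$ corresponds to the pair $(K_a,\nabla_vK_a)$. Along $T\times\{0\}$ the warping function is critical, so $\nabla K_a=0$ there. Hence $E|_\Lambda=\{J^D=0,\ J'=0\}$, and $Q$ vanishes on it. The smooth bundle maps $\zeta\mapsto\zeta^\perp$ and $\zeta\mapsto(J^D,J')$ thus agree over $\Lambda$, so they differ by $O(\rho|\zeta|)$. Together with~\eqref{eq:coercive}, this gives the inequality.
\end{proof}

\begin{lemma}\label{lem:error}
There is $C>0$, depending only on $g_0$, such that every adapted Hamiltonian $H$ satisfies
\[
|\cD_H(\zeta)|\leq C\|H\|_{C^4}\,\cD_{H_0}(\zeta)\qquad\text{for all }\zeta\in\Xi .
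\]
\end{lemma}

\begin{proof}
We first prove the following two properties.
\begin{itemize}
\item[(a)] The restriction of $\cD_H$ to $E$ is $O(\rho^2)$.
\item[(b)] Over $\Lambda$, we have $\cD_H(\zeta_1,\zeta_2)=0$ for all $\zeta_1\in E$ and $\zeta_2\in\Xi$.
\end{itemize}
Both are linear in $H$. They hold for $H''$, whose $2$-jet is $O(\rho^2)$. So assume that $H=H'$. Near $\Lambda$, its flow conserves $p$ and preserves each vector field $\partial_a$.

Where $\partial_a\in E$, we have $Q(\partial_a)=f_a$, with
\[
f_a(v)=\langle K_a,\nabla_vK_a\rangle=\frac{|a|^2}{(1-|z|^2)^2}\bigl(z_1\,dz_1(v)+z_2\,dz_2(v)\bigr).
\]
Thus $\cD_H(\partial_a)=\vec H f_a$. The function $f_a$ is a sum of products of two functions vanishing on $\Lambda$. Since $\vec H$ is tangent to $\Lambda$, the same is true of $\vec Hf_a$. This proves (a).

For (b), consider on $W$ the functions
\[
m_a(v)=\langle K_a,v\rangle=\frac{\langle p,a\rangle}{H_0},\qquad \hat m_a=\frac{\langle p,a\rangle}{|p|}.
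\]
At a point of $\Lambda$ with $\langle p,a\rangle=0$, we have $\nabla K_a=0$ and $H_0=|p|$. Hence, for $\zeta=(J,J')$,
\[
2Q(\partial_a,\zeta)=\langle K_a,J'\rangle=dm_a(\zeta)=d\hat m_a(\zeta).
\]
The set of such points is invariant under $\phi^H_t$, and $\hat m_a$ is a first integral. So $Q(d\phi^H_t\partial_a,d\phi^H_t\zeta)$ is constant in $t$, which proves (b).

The $C^2$-norm of the tensor $\cD_H$ is at most a constant times $\|H\|_{C^4}$. By (a), (b) and Taylor's formula, we get over $W$
\[
|\cD_H(\zeta)|\leq C'\|H\|_{C^4}\bigl(\rho^2|\zeta^E|^2+\rho|\zeta^E||\zeta^\perp|+|\zeta^\perp|^2\bigr),
\]
with $C'$ independent of $H$. Lemma~\ref{lem:coercive} now gives the result over $W$. Outside $W$, the form $\cD_{H_0}$ is uniformly positive definite and the estimate is immediate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Put $H=H_g\circ\Psi$. The Hamiltonian $H-H_0$ is adapted and $C^4$-small, so Lemma~\ref{lem:error} gives
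\begin{equation}\label{eq:monotone}
\cD_H\geq\tfrac12\cD_{H_0}\geq0 .
\end{equation}
By~\eqref{eq:conjugacy}, the form $Q_\Psi=Q\circ d\Psi^{-1}$ is nondecreasing along the orbits of $d\phi_t^{H_g}$.

(1) For $\zeta\in\Xi$ write $\zeta(t)=d\phi^{H_g}_t\zeta$. We claim that
\begin{equation}\label{eq:signs}
Q_\Psi(\zeta(-1))<0<Q_\Psi(\zeta(1))\qquad\text{for all nonzero }\zeta\in\cV .
\end{equation}
For $(g,\Psi)=(g_0,\mathrm{id})$, this holds because $|J|^2$ is convex in nonpositive curvature. By compactness of the unit sphere bundle of $\cV$, it holds for all nearby pairs.

We may also assume that $g$ has curvature $\leq1$, so that conjugate points are at least $\pi$ apart along any geodesic. Suppose that $\zeta\neq0$ and that $\zeta(0),\zeta(\tau)\in\cV$ with $\tau>0$. Then $\tau>2$. Applying~\eqref{eq:signs} at both ends gives
\[
0<Q_\Psi(\zeta(1))\leq Q_\Psi(\zeta(\tau-1))<0,
\]
a contradiction.

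(2) By~\eqref{eq:conjugacy}, it suffices to show that a nonzero bounded orbit $\xi(t)$ of $d\phi_t^H$ lies in $E|_\Lambda$. The function $Q(\xi(t))$ is bounded and nondecreasing. Its second derivative is bounded, because the orbit stays in a compact set. Hence its derivative $\cD_H(\xi(t))$ tends to $0$ as $t\to\pm\infty$.

By~\eqref{eq:monotone} and Lemma~\ref{lem:coercive}, every limit point of the orbit is either zero or in $E|_\Lambda$. In both cases $Q$ vanishes on it. So $Q(\xi(t))$ tends to $0$ at both ends, and is therefore identically zero. Then $\cD_H(\xi(t))=0$ for all $t$, which forces $\xi(t)\in E|_\Lambda$.
\end{proof}

\section{Analytic metrics without flat tori}\label{sec:examples}

In this section we prove Theorems~\ref{thmA} and~\ref{thmB}.

\subsection{The underlying manifold}
We use Schroeder's cusp closing construction~\cite{Sch}, a modification of one due to Thurston. We give the details because we need the tubes to have the exact form~\eqref{eq:tube}, with no rotational holonomy.

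\begin{proposition}\label{prop:base}
For every $n\geq4$ there is a closed analytic $n$-manifold $M$ with a smooth metric $g_0$ having standard tubes, such that the embedding $T\times D\subset M$ is analytic.
\end{proposition}

\begin{proof}
Take a noncompact finite volume hyperbolic $n$-manifold whose cusp sections are tori, for instance the quotient of $\HH^n$ by a neat finite index subgroup of $\mathrm{SO}^+(n,1;\Z)$. Fix disjoint horospherical cusp neighborhoods. By residual finiteness, we can pass to a finite normal cover in which the systoles of their boundary tori are as large as we wish. We treat each cusp of this cover separately. Its metric is $dt^2+e^{2t}h$ for $t\leq0$, where $h$ is a flat metric on an $(n-1)$-torus.

Let $h'$ be the diagonal part of $h$ in a Minkowski reduced basis of the lattice. Then $C_n^{-1}h\leq h'\leq C_nh$, where $C_n$ depends only on $n$. Fix a smooth function $\beta$ with values in $[0,1]$, equal to $0$ near $0$ and to $1$ on $(-\infty,-1]$. Replace the cusp metric by
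\[
dt^2+e^{2t}h_t,\qquad h_t=h+\beta(t/\tau)(h'-h).
\]
The slices are flat, with parallel shape operator $A=I+\frac12h_t^{-1}\dot h_t$. The curvature operator thus has the two blocks $-(\dot A+A^2)$ and $-A\wedge A$. Since $A=I+O(1/\tau)$ and $\dot A=O(1/\tau^2)$, we can fix $\tau$, depending only on $n$, so that the curvature is negative.

The metric $h'$ splits off a circle factor $\lambda^2d\theta^2$, with $\theta\in\R/2\pi\Z$. Put $r=t+\log(2\lambda)$. For $r\leq\log(2\lambda)-\tau$, the metric is now
\[
dr^2+\tfrac14e^{2r}\bigl(d\theta^2+|dx|^2\bigr),\qquad x\in\R^k/L,
\]
for some lattice $L$. Fix a smooth function $\psi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, and put
\[
f_\pm(r)=\tfrac12\bigl(e^r\pm\psi(r-R)e^{-r}\bigr).
\]
Fix $R\geq2$ so large that $f_\pm$, $f_\pm'$ and $f_\pm''$ are positive for $r>0$. Choose the finite cover so that $\log(2\lambda)-\tau>R$ for every cusp. Replace the region $r\leq R$ by the product of $\R^k/L$ with a disc with polar coordinates $(r,\theta)$, carrying the metric
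\[
dr^2+f_-^2\,d\theta^2+f_+^2\,|dx|^2,\qquad 0\leq r\leq R.
\]

The eigenvalues of its curvature operator are $-f_\pm''/f_\pm$, $-f_+'f_-'/(f_+f_-)$ and $-(f_+'/f_+)^2$. They are all negative for $r>0$. For $r\leq1$ we have $f_-=\sinh$ and $f_+=\cosh$, which gives~\eqref{eq:tube} in the coordinate $z=\tanh(r)e^{i\theta}$. At $z=0$, the kernel of the curvature operator consists of the bivectors tangent to the torus. So the resulting metric has standard tubes. Finally, the coordinates $(x,z)$ are analytically compatible with the hyperbolic charts, which gives the analytic structure.
\end{proof}

The tori in $T\times\{0\}$ are totally geodesic in a nonpositively curved manifold. Hence each $L_i\cong\Z^{n-2}$ injects into $\pi_1(M)$.

\subsection{Displacing the tori along a circle}
Choose a unit vector $e\in\R^k$ which is not orthogonal to any nonzero vector of any of the lattices $L_i$. Put
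\[
s(p)=\frac{\langle p,e\rangle^2}{|p|^2}\in[0,1],\qquad q(z)=z_1\bigl(1+4z_2-32|z|^2\bigr).
\]
The polynomial $q$ is chosen for the identity
\begin{equation}\label{eq:angular}
z_1\frac{\partial q}{\partial z_2}-z_2\frac{\partial q}{\partial z_1}=\bigl(4|z|^2-z_2\bigr)(1+8z_2).
\end{equation}
The first factor vanishes on the circle $C=\{z_2=4|z|^2\}$, which passes through $0$ and lies in $\{|z|\leq1/4\}$. Let $\Sigma=T\times C$. This is a compact analytic hypersurface of $M$.

Fix a smooth function $\chi(z)$ supported in the interior of $D$ and equal to $1$ for $|z|\leq1/3$. For small $\epsilon\geq0$, define a smooth metric $g_\epsilon$ through its Hamiltonian $H_\epsilon$ by
\[
H_\epsilon^2=H_0^2+\epsilon\,\chi(z)\,q(z)\,\langle p,e\rangle^2 .
\]
This metric is analytic near $\Sigma$. On the tubes it is invariant under translations of $x$, and the factors $T$ and $D$ are orthogonal. For $|z|\leq1/3$ and $p\neq0$,
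\begin{equation}\label{eq:Heps}
H_\epsilon^2=|\eta|_{\HH}^2+V_{\epsilon s(p)}(z)\,|p|^2,\qquad\text{where } V_\sigma(z)=1-|z|^2+\sigma q(z).
\end{equation}
By the implicit function theorem, for small $\sigma$ the function $V_\sigma$ has a unique critical point $w(\sigma)$ near $0$. It is smooth in $\sigma$, and
\begin{equation}\label{eq:w}
w(\sigma)=(\sigma/2,\,0)+O(\sigma^2).
\end{equation}
In particular $w$ is injective near $0$. Define
\[
\Lambda_\epsilon=\{z=w(\epsilon s(p)),\ \eta=0\}\subset S .
\]

\begin{lemma}\label{lem:Lambda}
For small $\epsilon>0$ the following hold.
\begin{enumerate}
\item The manifold $\Lambda_\epsilon$ is invariant under the geodesic flow of $g_\epsilon$, and its projection to $M$ lies in $\Sigma$.
\item There is a homogeneous symplectomorphism $\Psi_\epsilon$, supported over the tubes and commuting with the translations of $x$, such that $\Psi_\epsilon(\Lambda)=\Lambda_\epsilon$. Moreover $\Psi_\epsilon\to\mathrm{id}$ smoothly as $\epsilon\to0$.
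\end{enumerate}
\end{lemma}

\begin{proof}
(1) By~\eqref{eq:Heps}, the derivatives of $H_\epsilon$ in $x$, $z$ and $\eta$ vanish on $\Lambda_\epsilon$. So $p$, $\eta$ and $z$ are constant along orbits starting there. The function $1-|z|^2$ is rotation invariant, so for $\sigma\neq0$ the left side of~\eqref{eq:angular} vanishes at $w(\sigma)$. As $1+8z_2\neq0$ near the origin, $w(\sigma)\in C$. Also $w(0)=0\in C$.

(2) Let $\chi_1$ be a smooth function on $S$, independent of $x$, supported in the interior of $W$ and equal to $1$ near $\Lambda$. Let $\Psi_\epsilon$ be the time-one map of the Hamiltonian
\[
G_\epsilon=\chi_1\cdot\bigl(w_1(\epsilon s(p))\,\eta_1+w_2(\epsilon s(p))\,\eta_2\bigr).
\]
It does not depend on $x$, and tends smoothly to $0$ with $\epsilon$. On $\{\eta=0\}$, Hamilton's equations read $\dot x=0$, $\dot p=0$, $\dot\eta=0$ and $\dot z=\chi_1\,w(\epsilon s(p))$. For small $\epsilon$, orbits starting on $\Lambda$ stay in $\{\chi_1=1\}$ up to time one. Hence $\Psi_\epsilon(\Lambda)=\Lambda_\epsilon$.
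\end{proof}

\subsection{Analytic approximation}
Fix a distance defining the $C^\infty$-topology. For each small $\epsilon>0$, use Lemma~\ref{lem:interpolation} to choose an analytic metric $\hat g_\epsilon$, within distance $\epsilon$ of $g_\epsilon$, with the same $3$-jet as $g_\epsilon$ along $\Sigma$. Then $\hat g_\epsilon\to g_0$ as $\epsilon\to0$. Since the two metrics have the same Christoffel symbols along $\Sigma$, they have the same geodesics contained in $\Sigma$.

\begin{proposition}\label{prop:analytic}
For all sufficiently small $\epsilon>0$, the metric $\hat g_\epsilon$ has no conjugate points. If a complete geodesic of $\hat g_\epsilon$ carries a nonzero parallel normal Jacobi field $J$, then its lift to $S$ lies in $\Lambda_\epsilon$, and $J$ is tangent to the factor $T$.
\end{proposition}

\begin{proof}
Write
\[
H_{\hat g_\epsilon}\circ\Psi_\epsilon=H_\epsilon\circ\Psi_\epsilon+(H_{\hat g_\epsilon}-H_\epsilon)\circ\Psi_\epsilon .
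\]
By Lemma~\ref{lem:Lambda} and~\eqref{eq:conjugacy}, the first term does not depend on $x$ near $\Lambda$, and its flow preserves $\Lambda$. The $3$-jet of $H_{\hat g_\epsilon}-H_\epsilon$ vanishes at all covectors over $\Sigma$, hence along $\Lambda_\epsilon$. So the $3$-jet of the second term vanishes along $\Lambda$. The sum is thus adapted, and Theorem~\ref{thm:stability} applies for all small $\epsilon$.

A parallel Jacobi field gives a bounded orbit in $\Xi$, which must lie in $d\Psi_\epsilon(E|_\Lambda)$. Since $\Psi_\epsilon$ commutes with translations, this set consists of vectors $\partial_a$ based at points of $\Lambda_\epsilon$. Their projections to $M$ are tangent to $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $g=\hat g_\epsilon$ with $\epsilon>0$ small. Item (1) is part of Proposition~\ref{prop:analytic}.

Let $F\colon\R^m\to M$ be a flat with $m\geq2$. Every geodesic of $F$ carries a nonzero parallel normal Jacobi field, so its lift lies in $\Lambda_\epsilon$. Thus $F$ takes values in $\Sigma$, where $g=g_\epsilon$. The condition $\eta=0$ then says that $F$ is tangent to $T$. So $z$ has a constant value $z_F$ on $F$, and $F$ is an affine map into one of the Euclidean tori in $T\times\{z_F\}$.

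The covectors dual to the tangent vectors of $F$ form an $m$-dimensional subspace $P\subset\R^k$, and $w(\epsilon s(p))=z_F$ for all nonzero $p\in P$. Since $w$ is injective, $s$ is constant on $P-0$. Since $m\geq2$, the space $P$ meets $e^\perp$ nontrivially. Hence $s=0$ on $P$, that is, $P\subset e^\perp$ and $z_F=0$. On $T\times\{0\}$ the induced metric is $|dx|^2$, because $q(0)=0$. So $F$ is parallel to a subspace of $e^\perp$.

It follows that $m\leq k-1=n-3$. Also $F$ is injective, because $e^\perp$ contains no nonzero lattice vector. A flat torus would give a non-injective flat, so (2) holds. Conversely, all lines in $T\times\{0\}$ with direction in $e^\perp$ are geodesics, by Lemma~\ref{lem:Lambda}(1). So the translates of $e^\perp$ are $(n-3)$-flats. This proves (3).

Now let $n=4$. The lines parallel to $e^\perp$ in a lift of $T\times\{0\}$ are geodesics at bounded distance from each other. Suppose that there is a flat strip. By Proposition~\ref{prop:analytic}, it lies in $\Sigma$ and is tangent to $T$. Its image is therefore open in one of the $2$-tori in $T\times\{z\}$, for some $z\in C$. The second fundamental form of this torus is the same for $g$ and $g_\epsilon$, so it is translation invariant. It vanishes on an open set, hence everywhere. This contradicts (2), and proves (4).
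\end{proof}

\subsection{Asymptotic norms and Busemann functions}
For $p\neq0$, let $h_\epsilon(p)$ be the value of $H_\epsilon$ at $z=w(\epsilon s(p))$, $\eta=0$. This function is even and homogeneous of degree one. It is smooth in $(\epsilon,p)$, and $h_0(p)=|p|$. So for small $\epsilon$ it is a norm whose square has positive definite Hessian. Let $N_\epsilon$ be the dual norm. The Legendre map $\cL_\epsilon=\frac12\nabla h_\epsilon^2$ is a homogeneous diffeomorphism of $\R^k-0$ which depends continuously on $\epsilon$, and
\[
\cL_0=\mathrm{id},\qquad N_\epsilon\circ\cL_\epsilon=h_\epsilon,\qquad \cL_\epsilon^{-1}=\tfrac12\nabla N_\epsilon^2 .
\]

Write $w=w(\epsilon s(p))$. As this is a critical point of $H_\epsilon$ in the variable $z$, the vector $\cL_\epsilon(p)$ is the value of $\frac12\partial_pH_\epsilon^2$ there. Thus
\begin{equation}\label{eq:Legendre}
\cL_\epsilon(p)=(1-|w|^2)\Bigl(p+\kappa_\epsilon\bigl(s(p)\bigr)\langle p,e\rangle e\Bigr),
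\end{equation}
where, by~\eqref{eq:w},
\begin{equation}\label{eq:kappa}
\kappa_\epsilon(s)=\frac{\epsilon\,q(w(\epsilon s))}{1-|w(\epsilon s)|^2}=\frac{\epsilon^2s}{2}+O(\epsilon^3).
\end{equation}
Fix one of the lattices $L=L_i\subset\pi_1(M)$.

\begin{lemma}\label{lem:pairing}
For the metric $\hat g_\epsilon$ and nonzero $\alpha,\gamma\in L$, we have
\[
\ell(\gamma)=N_\epsilon(\gamma),\qquad B(\alpha,\gamma)=\langle\alpha,\cL_\epsilon^{-1}\gamma\rangle .
\]
\end{lemma}

\begin{proof}
By Hamilton's equations for $\frac12H_\epsilon^2$, the curve $t\mapsto(t\cL_\epsilon(p),w(\epsilon s(p)))$ is a geodesic of speed $h_\epsilon(p)$. It lies in $\Sigma$, so it is also a geodesic of $\hat g_\epsilon$. For $p=\cL_\epsilon^{-1}\gamma$, it lifts to an axis of $\gamma$, which is translated by $h_\epsilon(p)=N_\epsilon(\gamma)$. This gives the first formula.

The homomorphism $B(\cdot,\gamma)$ extends to a linear form on $\R^k$. By~\eqref{eq:CS} and the density of rational directions, this form is at most $N_\epsilon(\gamma)N_\epsilon(\cdot)$, with equality at $\gamma$. As $N_\epsilon$ is differentiable at $\gamma$, the form is the differential of $\frac12N_\epsilon^2$ there.
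\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Fix a small $\epsilon>0$. By~\eqref{eq:Legendre}, the map $\cL_\epsilon$ is the identity on $e^\perp$ and preserves the line $\R e$. If $N_\epsilon$ were Euclidean, then $\cL_\epsilon$ would be linear, and $\cL_\epsilon(p)-p$ would always be a multiple of $e$. This fails when $0<s(p)<1$, since then $w\neq0$. So the asymptotic norm is not Euclidean.

Suppose now that $k\geq3$. For a tuple $v=(v_1,\dots,v_k)$ of nonzero vectors, put
\[
\Delta_\epsilon(v)=\det(v_1,\dots,v_k)\,\det(\cL_\epsilon^{-1}v_1,\dots,\cL_\epsilon^{-1}v_k).
\]
For lattice vectors this is $\det[B(v_i,v_j)]$, by Lemma~\ref{lem:pairing}. Let $u_1,\dots,u_{k-1}$ be an orthonormal basis of $e^\perp$, and set
\[
p_1=u_1,\quad p_2=u_2+e,\quad p_3=u_1+u_2+(1+t)e,\quad p_j=u_{j-1}\ \ (4\leq j\leq k).
\]
The determinant of the $p_j$ changes sign at $t=0$. At $t=0$, the vectors $v_j=\cL_\epsilon(p_j)$ are positive multiples of
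\[
u_1,\quad u_2+\bigl(1+\kappa_\epsilon(\tfrac12)\bigr)e,\quad u_1+u_2+\bigl(1+\kappa_\epsilon(\tfrac13)\bigr)e,\quad u_{j-1}\ \ (4\leq j\leq k).
\]
They are linearly independent, because $\kappa_\epsilon(\frac12)\neq\kappa_\epsilon(\frac13)$ by~\eqref{eq:kappa}. Hence $\Delta_\epsilon(v)<0$ for some small $t$.

By continuity and homogeneity, there is a tuple $\gamma=(\gamma_1,\dots,\gamma_k)$ in $L$ with $\Delta_\epsilon(\gamma)<0$. Its entries are linearly independent, so $\Delta_0(\gamma)=\det(\gamma)^2>0$. Therefore $\Delta_{\epsilon'}(\gamma)=0$ for some $\epsilon'\in(0,\epsilon)$. The metric $\hat g_{\epsilon'}$ has the required property, and $\epsilon$ can be taken arbitrarily small.
\end{proof}

\section{Axes of analytic metrics}\label{sec:axes}

\subsection{Dimension of the set of axes}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Write $Z=Z(\gamma)$. The map $v\mapsto(x,\exp_xv)$ is an analytic diffeomorphism from $TX$ to $X\times X$, and $\gamma$ has no fixed point. So $d_\gamma$ is analytic. By Proposition~\ref{prop:axes}, it induces a proper analytic function on $X/Z$ whose critical set is its minimum set $\bar A=A_\gamma/Z$. In particular $\bar A$ is a compact analytic set.

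(1) By Theorem~\ref{thm:analytic_sets}(1), $\bar A$ is a strong deformation retract of a neighborhood $\Omega$. By properness, $\Omega$ contains a sublevel set $\{d_\gamma\leq\ell(\gamma)+\delta\}$ with $\delta>0$. The gradient flow gives a strong deformation retraction of $X/Z$ onto this sublevel set. Composing the two deformations shows that $\bar A$ is a strong deformation retract of $X/Z$.

Thus $A_\gamma$ is contractible, and $\bar A$ is a finite $K(Z,1)$ complex of dimension $d$. This gives $\cd Z\leq d$. By Theorem~\ref{thm:analytic_sets}(2), $H_d(Z;\Z/2)=H_d(\bar A;\Z/2)\neq0$. So $\cd Z=d$.

(2) Let $V(x)$ be the unit vector at $x$ pointing to $\gamma x$. This is an analytic vector field, and the axes are its integral curves in $A_\gamma$. Let $b$ be the Busemann function of one axis, and put $Y=A_\gamma\cap b^{-1}(0)$. By Proposition~\ref{prop:axes}(3), the flow of $V$ gives a homeomorphism
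\[
Y\times\R\cong A_\gamma .
\]
So $Y$ is the space of axes, and it is contractible. The closed geodesics in the class of $\gamma$ correspond to the orbits of the countable group $Z$ on $Y$.

If $Z$ is cyclic, then $\dim A_\gamma=1$ by (1). So $Y$ contains no arc, and is a point. Conversely, if $Y$ is a point, then $Z$ acts freely and properly on a line and is cyclic. If $Y$ is not a point, it contains an arc and is uncountable.

(3) Here $\dim A_\gamma=2$. Let $N$ be a small analytic hypersurface transverse to $V$ at a point of $A_\gamma$. Axes are minimizing, so each meets $N$ at most once. Hence $Y$ is locally homeomorphic to the analytic set $A_\gamma\cap N$, which has dimension at most one. Since $Y$ is contractible and not a point, it is a locally finite tree. By Theorem~\ref{thm:analytic_sets}(3), all valences are even, so it has no leaves.

The group $Z/\langle\gamma\rangle$ acts properly and cocompactly on $A_\gamma/\langle\gamma\rangle\cong Y\times S^1$, hence on $Y$. This group has two ends, so $Y$ has two ends. A tree with no leaves and two ends is a line. So $A_\gamma$ is a plane, and $\bar A$ is a closed surface with fundamental group $\Z^2$.
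\end{proof}

\subsection{Manifolds with no analytic metric without conjugate points}

\begin{proof}[Proof of Corollary~\ref{corD}]
Glue the exterior $E_1$ of the trefoil knot to the exterior $E_2$ of the figure-eight knot along their boundaries, and call the result $M_3$. Leeb~\cite{Leeb} proved that a closed orientable Haken $3$-manifold with a hyperbolic piece in its torus decomposition carries a smooth metric of nonpositive curvature. So $M_3$ carries one, and so does $M=M_3\times T^{n-3}$.

We have $\pi_1(M_3)=G_1*_\Pi G_2$, where $G_i=\pi_1(E_i)$ and $\Pi\cong\Z^2$. Let $\gamma\in\Pi$ be the class of a regular Seifert fibre of $E_1$. It is central in $G_1$. In the Bass--Serre tree, it therefore fixes every edge at the vertex $v$ stabilized by $G_1$. Since $E_2$ is hyperbolic, $\Pi$ is malnormal in $G_2$, so $\gamma$ fixes only one edge at each neighbor of $v$. The fixed subtree of $\gamma$ is thus the star of $v$. The centralizer of $\gamma$ preserves this star, so it fixes $v$ and equals $G_1$.

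In $\pi_1(M)$, the centralizer of $\gamma$ is then $G_1\times\Z^{n-3}$. The manifold $E_1$ is aspherical and has the homotopy type of a $2$-complex, and $G_1$ contains $\Z^2$. So this centralizer has cohomological dimension $n-1$. But $E_1$ has the homology of a circle, so
\[
H_{n-1}(G_1\times\Z^{n-3};\Z/2)=0 .
\]
By Theorem~\ref{thmC}(1), $\pi_1(M)$ is not the fundamental group of a closed analytic manifold without conjugate points.
\end{proof}

\end{document}
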